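\documentclass[10pt,leqno]{article}
\usepackage{amsmath,amssymb,a4wide}
\newcounter{stat}[subsubsection]
\renewcommand{\thestat}{\thesubsubsection.\arabic{stat}}
\numberwithin{equation}{subsubsection}
\newcommand{\pg}[1]{\par\medskip\refstepcounter{subsubsection}\noindent\textbf{\thesubsubsection.\ #1} --- }
\newenvironment{st}[1]{\par\medskip\refstepcounter{stat}\noindent\textbf{#1 \thestat.} --- \itshape}{\par\medskip}
\newenvironment{pf}{\par\noindent\textbf{Proof.} --- }{\hfill$\square$\par\medskip}
\newcommand{\A}{\mathbb A}\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\ag}{\mathfrak a}\newcommand{\sg}{\mathfrak s}
\newcommand{\Ac}{\mathcal A}\newcommand{\Bc}{\mathcal B}\newcommand{\Cc}{\mathcal C}
\newcommand{\Dc}{\mathcal D}\newcommand{\Fc}{\mathcal F}\newcommand{\Sc}{\mathcal S}
\newcommand{\Tc}{\mathcal T}\newcommand{\Uc}{\mathcal U}\newcommand{\Vc}{\mathcal V}
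\newcommand{\Wc}{\mathcal W}\newcommand{\PW}{\mathcal{PW}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}\newcommand{\Rr}{\mathrm R}
\newcommand{\la}{\lambda}\newcommand{\ph}{\varphi}\newcommand{\eps}{\varepsilon}
\newcommand{\sn}{\mathsf n}\newcommand{\Hy}{\mathsf H}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\title{A Paley--Wiener theorem for the Schwartz space of $G(F)\backslash G(\A)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a connected reductive group over a number field. We determine the image of Casselman's space of rapidly decreasing functions on the automorphic quotient under integration against Eisenstein series. Casselman had treated $\SL_2$. As in Arthur's theorem for real groups, the image is cut out by decay conditions and by the linear relations among Eisenstein series. For the Borel Eisenstein series of $\GL_n(\Z)$ we make the answer explicit: the transforms are the symmetric entire functions with a prescribed decay that satisfy one vanishing condition at the zeros of the Riemann zeta function. On the way we prove, for every $G$, a mean square bound in the closed positive chamber for Eisenstein series induced from the discrete spectrum.
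\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivations}

\pg{The problem.} Let $G$ be a connected reductive group over a number field $F$, and let $[G]=A_G^\infty G(F)\backslash G(\A)$. The Schwartz space $\Sc([G])$ of \cite{Ca89} consists of the smooth functions on $[G]$ whose right derivatives all decay faster than any power of the height. Such a function can be integrated against every Eisenstein series, and the resulting meromorphic functions determine it. The Paley--Wiener problem asks which families of meromorphic functions arise in this way.

Casselman answered this for quotients of $\SL_2(\R)$ in \cite{Ca04}, as part of a programme to base the theory of automorphic forms on $\Sc([G])$ and its dual. To our knowledge no answer was known in higher rank, even for $\GL_3$. We give one for every $G$.

\pg{Earlier work.} Langlands \cite{La} described the image of $L^2([G])$. The decomposition of $\Sc([G])$ along cuspidal data is treated in \cite{BCZ}. Franke \cite{Fr98} showed that every automorphic form is a sum of Laurent coefficients of Eisenstein series. This can be seen as the local form of the problem, at one infinitesimal character, and we shall use it. For $\GL_n$, pointwise bounds for Eisenstein series are due to Lapid \cite{Lap13} for cuspidal data, and to Chaudouard \cite{Ch} and Boisseau \cite{Bo} for discrete data. They give necessary conditions on the transforms. The larger Harish-Chandra Schwartz space, studied in \cite{Lap13,De}, involves only the unitary axis and is not considered here. Our model is Arthur's Paley--Wiener theorem for real reductive groups \cite{Ar83}.

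\subsection{Statement of the main result}

\pg{The transform.} We fix a level $J$, and all functions are right $J$-invariant. Let $P$ be a standard parabolic subgroup. Let $\Ac^2_P$ be the space of automorphic forms induced from the discrete spectrum of its Levi factor. It is an orthogonal sum of finite dimensional spaces $\Ac^2_{P,b}$, indexed by \emph{blocks} $b$. A block is a pair formed by a cuspidal datum and a $K_\infty$-type. We choose an orthonormal basis $\Bc_P=\bigcup_b\Bc_{P,b}$ adapted to this sum and made of eigenvectors of the Laplacian, with eigenvalues $\Lambda_\ph\geq1$. Section \ref{sec:prel} gives the details. For $f\in\Sc([G])$, $\ph\in\Ac^2_P$ and $\la\in\ag_{P,\C}$ we put
$$\hat f_P(\ph,\la)=\int_{[G]}f(x)E(x,\ph,\la)\,dx .$$

Let $\Uc_P$ be the closed tube of those $\la\in\ag_{P,\C}$ whose real part is dominant. By proposition \ref{prop:poles}, there is a polynomial $p=p_{P,b}$ such that $pE(\ph,\cdot)$ is holomorphic near $\Uc_P$ for all $\ph\in\Ac^2_{P,b}$. It is a product of factors $\ip{\la}{\alpha^\vee}-c$, where $\alpha$ is a positive root and $c>0$. We fix any polynomial with these two properties.

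\pg{The Paley--Wiener space.} For a standard parabolic subgroup $Q$, let $\varpi_Q$ be the sum of the fundamental weights lying in $\ag_Q$. Thus $\varpi_G=0$. Let $A_0$ be a large constant depending only on $G$. We define $\PW$ as the space of families $\Phi=(\Phi_P(\ph,\la))_P$, linear in $\ph\in\Ac_P^2$ and meromorphic in $\la$ near $\Uc_P$, that satisfy three conditions.
\begin{itemize}
\item[(PW1)] For $\ph\in\Bc_P$, the function $p\Phi_P(\ph,\cdot)$ is holomorphic near $\Uc_P$. For every polynomial $q$, the integral $\int_{\mu+i\ag_P}|qp\Phi_P(\ph,\cdot)|^2$ stays bounded when $\mu$ runs over a bounded set of dominant elements of $\ag_P$.
\item[(PW2)] Let $\ph_i\in\Bc_{P_i}$ and $\la_i\in\Uc_{P_i}$ be finite families, and let $D_i$ be differential operators in $\la$ with constant coefficients. Then
$$\sum_iD_i(pE)(\ph_i,\la_i)=0\quad\Longrightarrow\quad\sum_iD_i(p\Phi_{P_i})(\ph_i,\la_i)=0 .$$
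\item[(PW3)] For all $Q$, all $A\geq A_0$ and all $k\geq0$, the following sum is finite:
$$\|\Phi\|^2_{Q,A,k}=\sum_{P\subset Q}\sum_{\ph\in\Bc_P}\int_{i\ag_P}(\Lambda_\ph+\|\la\|^2)^{2k}\,|\Phi_P(\ph,A\varpi_Q+\la)|^2\,d\la .$$
\end{itemize}
The semi-norms $\|\cdot\|_{Q,A,k}$ define the topology of $\PW$. Condition (PW2) is the analogue of the Arthur--Campoli relations.

\pg{Main theorem.} No hypothesis on $G$ is needed.

\begin{st}{Theorem}\label{thm:main}
The map $f\mapsto\hat f$ is a topological isomorphism from $\Sc([G])$ onto $\PW$.
\end{st}

Few of the relations (PW2) have to be checked in practice. Theorem \ref{thm:block} uses only the functional equations and certain relations at generic points of the hyperplanes $p=0$.

\subsection{Lattices and the zeros of the zeta function}

\pg{The completed series.}\label{pg:zeta} Take $G=\GL_n$ over $\mathbb Q$. Let $X_n=\GL_n(\Z)\backslash\GL_n(\R)/\R_{>0}O(n)$ and let $E(x,\la)$ be the Borel Eisenstein series on $X_n$. Here $\la\in\C^n$ has sum zero. Put
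$$\xi(s)=s(s-1)\pi^{-s/2}\Gamma(s/2)\zeta(s),\qquad\gamma(s)=\frac{s-1}{s}\,\xi(s+1),\qquad E^\sharp(x,\la)=E(x,\la)\prod_{i<j}\gamma(\la_i-\la_j).$$
Let $\Wc_n$ be the space of symmetric entire functions $U(\la)$ with the following two properties.
\begin{itemize}
\item[(W1)] For all $k$ we have $U(\la)\ll(1+\|\la\|)^{-k}\exp\big(-\frac\pi4\sum_{i<j}|\Im(\la_i-\la_j)|\big)$ when $\Re\la$ is bounded.
\item[(W2)] If $n\geq3$, the restriction of $U$ to the hyperplane $\la_1=\la_2+1$ is divisible by $\xi(\la_3-\la_2)$.
\end{itemize}

\begin{st}{Theorem}\label{thm:zeta}
The functions $\la\mapsto\int_{X_n}f(x)E^\sharp(x,\la)\,dx$, for $f\in\Sc(X_n)$, are exactly the elements of $\Wc_n$.
\end{st}

For $n=2$ this is Casselman's theorem in another normalization. Condition (W2) is a wheel condition in the sense of Feigin and Odesskii \cite{FO}. Kapranov, Schiffmann and Vasserot \cite{KSV} identified the algebra of Borel pseudo-Eisenstein series with a shuffle algebra, and related its cubic relations to the zeros of $\zeta$. For the Laurent polynomial shuffle algebras of quivers, Negu\c t \cite{Ne} proved that wheel conditions characterize the image. Theorem \ref{thm:zeta} is an analytic counterpart of that result over $\Z$.

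\subsection{Bounds in the positive chamber}

\pg{A mean square estimate.} Both directions of theorem \ref{thm:main} depend on the next bound.

\begin{st}{Theorem}\label{thm:introbound} \emph{(see theorem \ref{thm:bound})}
Let $\ph\in\Bc_P$ and $B>0$. There are $d$ and $N$ such that, for $x\in[G]$ and for dominant $\mu\in\ag_P$ with $\|\mu\|\leq B$,
$$\int_{\mu+i\ag_P}|p(\la)E(x,\ph,\la)|^2(1+\|\la\|)^{-d}\,d\la\ll\|x\|^N .$$
\end{st}

Average bounds for $\mu=0$ are known, see \cite{JK}. The pointwise bounds for $\GL_n$ quoted above rest on zero-free regions for Rankin--Selberg $L$-functions. No such regions are available for general $G$. This is why $\PW$ is defined by $L^2$-norms, and we claim no pointwise bound in general.

\subsection{About the proof}

\pg{The sign of the exponents.} The starting point is an idea of Chaudouard \cite{Ch}. The constant term of a discrete Eisenstein series splits into a main part and terms whose exponents are displaced by $w\nu$, where $\nu$ is an exponent of a square-integrable form. This displacement has a definite sign, so those terms become harmless after truncation. The sign property also appears in \cite{Lap11}. In \cite{Ch} it serves to isolate the main part of a truncated period. We use it to subtract the main term of $E(\ph,\la)$ on a thin sector around the ray through $\Re\la$. What remains grows strictly more slowly than $E(\ph,\la)$.

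\pg{Increasing the rate of decay.} Given $\Phi\in\PW$ supported on one block, Langlands' theorem provides $f\in L^2([G])$ with $\hat f=\Phi$ on the unitary axis. We must show that $f$ decays rapidly. Shifting contours as in \cite{La} would leave the positive chamber, where we have no bounds. We consider instead the best exponential rate of decay $t$ of $f$, in the manner of Froese and Herbst \cite{FH}.

The sign property gives $t>0$. Suppose that $t$ is finite. The truncated series can then be paired with $f$ slightly beyond $\|\Re\la\|=t$. By Franke's theorem and (PW2), this pairing has the same polar parts as $\Phi$. The difference is therefore holomorphic. It is the Laplace transform of a constant term of $f$ on the sector, so $f$ decays faster than was assumed.

\subsection{Organization of the paper}

\pg{Plan.} Section \ref{sec:prel} fixes notation and states the results we quote. Section \ref{sec:eis} deals with the growth, the poles and the mean square of discrete Eisenstein series. Theorem \ref{thm:main} is proved in section \ref{sec:pw}, and theorem \ref{thm:zeta} in section \ref{sec:gl}.

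\section{Preliminaries}\label{sec:prel}

\subsection{Notations}

\pg{Groups.} We fix a minimal parabolic subgroup $P_0$ and a maximal compact subgroup $K=K_\infty K_f$ in good position. The level $J$ is open and normal in $K_f$. Parabolic subgroups $P=M_PN_P$ are always standard. We follow Arthur's notation, except that $\ag_P$ stands for $\ag_P^G$ and that $H_P$ takes values in this space. We write $H=H_{P_0}$ and $\rho=\rho_{P_0}$. The Weyl groups of $G$ and $M_P$ are $W$ and $W^P$, and $\Delta_0^P$ is the set of simple roots of $M_P$.

Let $\Dc=1-\Omega_G+2\Omega_{K_\infty}$ be the Laplacian built from the Casimir operators. It acts through the right action $\Rr$. We identify $\ag_0$ with its dual by the corresponding scalar product, extended bilinearly to $\ag_{0,\C}$. For $X\in\ag_0$, let $X_+$ be the dominant element nearest to $X$. It satisfies $\ip{X}{X_+}=\|X_+\|^2$.

\pg{Function spaces.} Put $[G]_Q=A_G^\infty M_Q(F)N_Q(\A)\backslash G(\A)$. Let $\|\cdot\|_Q\geq1$ be a right $K$-invariant height on it. The Fr\'echet space $\Tc_N([G]_Q)$ consists of the smooth functions whose right derivatives are all $O(\|x\|_Q^N)$. The constant term of $\psi$ along $Q$ is $\psi_Q$.

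For every $m$ there are $k\geq1$ and $g_1,g_2\in C_c^m(G(\A))$, bi-invariant under $J$ and invariant under $K_\infty$-conjugation, such that
\begin{equation}\label{eq:param}
\psi=\Rr(g_1)\psi+\Rr(g_2)\Dc^k\psi
\end{equation}
for all smooth $\psi$, see \cite[\S4]{Ar78}. By the Cauchy--Schwarz inequality there is $N_0$, depending only on $G$, such that for every $X$ in the enveloping algebra and a suitable $k$,
\begin{equation}\label{eq:sob}
\Rr(X)\psi(x)\ll\|x\|_Q^{N+N_0}\Big(\big\|\,\|\cdot\|_Q^{-N}\psi\big\|_{L^2}+\big\|\,\|\cdot\|_Q^{-N}\Dc^k\psi\big\|_{L^2}\Big).
\end{equation}

\pg{Rates.} Fix a Siegel set $\sg$ that covers $[G]$. For a function $\psi$ on $[G]$ and $r\in\R$, put
$$|\psi|_r=\sup_{x\in\sg}|\psi(x)|\,e^{-\ip{\rho}{H(x)}-r\|H(x)\|}.$$
We write $|\psi|_{r,Z}$ when $x$ is restricted to lie above $Z\subset[G]$. If $r<t$, then $\int_{[G]}|f\psi|\ll|f|_{-t}|\psi|_r$.

\subsection{Sectors}

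\pg{Definition.}\label{pg:sect} A \emph{direction} is a dominant unit vector $Y\in\ag_0$. It determines $Q=Q_Y$, whose Levi factor has as simple roots those orthogonal to $Y$. Every $x\in[G]_Q$ can be written $x=e^{uY}x'$ with $u=\ip{Y}{H_Q(x)}$. For $\delta$ small, and then $T$ large, we define the sector
$$\Cc=\Cc(\delta,T)=\{x\in[G]_Q\mid u>T,\ \|x'\|_Q<e^{\delta u}\}.$$
Reduction theory gives the first two properties below. The third is the approximation by the constant term, \cite[I.2.10--I.2.12]{MW}.
\begin{itemize}
\item[(S1)] The inverse image of $\Cc$ in $A_G^\infty Q(F)\backslash G(\A)$ maps injectively to $[G]$. We call its image $C=C(\delta,T)$, and we regard functions on $\Cc$ as functions on $C$. For $x\in\sg$ above $C$ we have $H(x)=uY+O(\delta u)$.
\item[(S2)] The set $C$ contains every $x\in\sg$ such that $\|H(x)\|$ is large and $H(x)/\|H(x)\|$ is close enough to $Y$.
\item[(S3)] For all $N$ and $B$ there is a continuous semi-norm $\sn$ on $\Tc_N([G])$ such that $|\psi-\psi_Q|\leq\sn(\psi)e^{-Bu}$ on $C$.
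\end{itemize}
If one sector is chosen for each direction, then by (S2) finitely many of them cover $[G]$ outside a compact set. By (S1), for fixed $n$ and $N$ and bounded $r$,
\begin{equation}\label{eq:conv}
\big|(1+u)^ne^{(\ip{\rho}{Y}+r)u}\|x'\|_Q^N\big|_{r+c\delta,\,C}\ll1 ,
\end{equation}
where $c$ does not depend on $\delta$.

\pg{Growth along a ray.} Let $\partial_Y$ be the derivative along left translation by $e^{uY}$ on $[G]_Q$.

\begin{st}{Lemma}\label{lem:ray}
Given $n$ and $N$, there is a continuous semi-norm $\sn$ on $\Tc_N([G]_Q)$ with the following property. Suppose that $\psi\in\Tc_N([G]_Q)$ is killed by $\prod_{j=1}^n(\partial_Y-\ip{\rho}{Y}-z_j)$, where $\Re z_j\leq r$. Then for $u\geq0$,
$$|\psi(e^{uY}x')|\leq\sn(\psi)\,(1+\max|z_j|)^n(1+u)^ne^{(\ip{\rho}{Y}+r)u}\|x'\|_Q^N .$$
\end{st}

\begin{pf}
Put $v(u)=e^{-\ip{\rho}{Y}u}\psi(e^{uY}x')$ and $v_j=\prod_{i\leq j}(\partial_u-z_i)v$. Let $e_z(u)=e^{zu}$ on $u\geq0$. Then $v=\sum_{j<n}v_j(0)\,e_{z_1}*\dots*e_{z_{j+1}}$, and the convolution is at most $u^je^{ru}$ in modulus. At a point $mk$ with $m\in M_Q(\A)$ and $k\in K$, the operator $\partial_Y$ is the right derivative along $\mathrm{Ad}(k^{-1})Y$. This bounds the numbers $v_j(0)$.
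\end{pf}

\subsection{Results from the theory of Eisenstein series}

\pg{Discrete forms.}\label{pg:disc} Automorphic forms are $K$-finite, and exponents are normalized by $\rho$. A function of uniform moderate growth whose cuspidal components all vanish is zero, \cite[I.3.4]{MW}.

Langlands' construction of the discrete spectrum (\cite[ch.~7]{La}, \cite[ch.~V, VI]{MW}) shows that $\Ac^2_{P,b}$ is finite dimensional and that its elements have real exponents. By the criterion \cite[I.4.11]{MW}, an exponent of $\ph\in\Ac_P^2$ along $P'\subset P$ has the form
\begin{equation}\label{eq:neg}
\nu=-\sum_{\alpha\in\Delta_0^P}c_\alpha\alpha,\qquad c_\alpha\geq0,\quad\text{and } c_\alpha>0\text{ for }\alpha\notin\Delta_0^{P'} .
\end{equation}
For $\ph\in\Bc_P$ we have $\Dc\ph=\Lambda_\ph\ph$. Inside a block, $\Lambda_\ph+\|\nu\|^2$ has the same value for all $\ph$ and all cuspidal exponents $\nu$ of $\ph$. So $a(\ph)=\|\nu\|^2$ depends only on $\ph$.

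\pg{Eisenstein series.} We refer to \cite{MW,BL}. The series $E(\ph,\la)$ is meromorphic in $\la$, locally with values in some $\Tc_N([G])$. Its singularities lie on a locally finite set of hyperplanes $\ip{\la}{\alpha^\vee}=c$, none of which meets $i\ag_P$. For $\ph\in\Bc_P$ it is an eigenfunction of $\Dc$ with eigenvalue $\Lambda_\ph-\ip{\la}{\la}$. It satisfies $E(M(w,\la)\ph,w\la)=E(\ph,\la)$. The operators $M(w,\la)$ preserve blocks and are unitary on $i\ag_P$. For $P\subset Q$, the series over $P(F)\backslash Q(F)$ is written $E^Q$.

Let ${}_QW_P$ be the set of minimal representatives of $W^Q\backslash W/W^P$. For $w$ in this set, let $P_w\subset P$ have Levi factor $M_P\cap w^{-1}M_Qw$. By \cite[lemma 6.10]{BL},
\begin{equation}\label{eq:ct}
E(\ph,\la)_Q=\sum_{w\in{}_QW_P}E^Q(M(w,\la)\ph_{P_w},w\la).
\end{equation}
The exponents of the term $w$ are the projections on $\ag_Q$ of the points $w(\la+\nu)$, where $\nu$ is an exponent of $\ph_{P_w}$. Their multiplicities are bounded independently of $\la$. Only the terms with $wM_{P_w}w^{-1}=M_Q$ contribute to the cuspidal component along $Q$.

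By M\"uller's theorem \cite{Mu}, the matrix coefficients of the rank one intertwining operators on cusp forms are meromorphic functions of finite order.

\pg{Spectral decomposition.}\label{pg:planch} For $v\in L^2([G]_Q)$, $P\subset Q$ and $\la\in i\ag_P$, put $\Fc^Qv(\ph,\la)=\int v\,E^Q(\ph,\la)$. This is defined by continuity when the integral diverges. Langlands' theorem for $M_Q$ gives constants $c_P^Q>0$ such that
\begin{equation}\label{eq:planch}
\|v\|^2=\sum_{P\subset Q}c_P^Q\sum_{\ph\in\Bc_P}\int_{i\ag_P}|\Fc^Qv(\ph,\la)|^2d\la,\qquad v=\sum_{P\subset Q}c_P^Q\sum_{\ph\in\Bc_P}\int_{i\ag_P}\Fc^Qv(\ph,\la)E^Q(\bar\ph,-\la)\,d\la .
\end{equation}
The image of $\Fc^G$ consists of all square-integrable families that satisfy the functional equations.

Keeping only the $\ph$ attached to a cuspidal datum $\chi$ defines a projector $\Pi_\chi$. We use \cite[theorem 2.9.4.1 and lemma 2.10.1.1]{BCZ}. The projector $\Pi_\chi$ extends to functions of uniform moderate growth and commutes with constant terms. There is $N_1$ such that, for every $N$, the kernel of $\Rr(g)\Pi_\chi$ on $[G]_Q$ satisfies
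\begin{equation}\label{eq:ker}
K_{g,\chi}(x,y)\ll\|x\|_Q^{N+N_1}\|y\|_Q^{-N}.
\end{equation}
The implied constant is a continuous semi-norm in $g$. Hence the bound holds for $g\in C_c^m(G(\A))$ once $m$ is large in terms of $N$.

\pg{Franke's theorem.} Let $q\neq0$ be a polynomial such that $qE(\ph,\cdot)$ is holomorphic at $\la$. A \emph{Laurent coefficient at $(\ph,\la)$} is a linear combination of the Taylor coefficients of $qE(\ph,\cdot)$ at $\la$. The notion does not depend on $q$, since multiplication by a nonzero polynomial is injective on formal series.

\begin{st}{Theorem}\label{thm:franke} \emph{(Franke)}
Let $\psi$ be an automorphic form on $[G]$ such that $\|(\Re\eta)_+\|\leq r$ for all its cuspidal exponents $\eta$. Then $\psi$ is a finite sum of Laurent coefficients at pairs $(\ph_i,\la_i)$ with $\ph_i\in\Bc_{P_i}$, $\la_i\in\Uc_{P_i}$ and $\|\Re\la_i\|\leq r$.
\end{st}

This is \cite[theorem 14]{Fr98} for a filtration indexed by the norm. That choice is allowed because the norm on dominant elements is strictly increasing for the dominance order.

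\section{Discrete Eisenstein series in the positive chamber}\label{sec:eis}

\subsection{Exponents and growth}

\pg{The sign property.} The next lemma is a form, valid for all $G$, of the negativity used in \cite{Ch,Lap11}.

\begin{st}{Lemma}\label{lem:sign}
Let $w\in{}_QW_P$, let $\nu$ be an exponent of $\ph_{P_w}$, and let $Y$ be dominant. Then $\ip{w\nu}{Y}\leq0$. The inequality is strict if $Y$ is a direction, $Q=Q_Y$ and $P_w\neq P$.
\end{st}

\begin{pf}
The roots $w\alpha$, for $\alpha\in\Delta_0^P$, are positive, so \eqref{eq:neg} gives the inequality. If $\alpha\in\Delta_0^P\setminus\Delta_0^{P_w}$, then $w\alpha$ is not a root of $M_Q$. When $Q=Q_Y$ this gives $\ip{w\alpha}{Y}>0$.
\end{pf}

\pg{Growth.} The size of an Eisenstein series is governed by $\Re\la$.

\begin{st}{Lemma}\label{lem:growth}
Fix $\ph$, $N$, $B$ and $\eps>0$. There are $n$ and a continuous semi-norm $\sn$ on $\Tc_N([G])$ with the following property. Let $q$ be a polynomial such that $qE(\ph,\cdot)$ is holomorphic at $\la$, with value $\psi\in\Tc_N([G])$. If $\|\Re\la\|\leq B$, then for $x\in\sg$,
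$$|\psi(x)|\leq\sn(\psi)(1+\|\la\|)^n\max_{w\in W}e^{\ip{\rho+w\Re\la}{H(x)}+\eps\|H(x)\|}.$$
\end{st}

\begin{pf}
Let $Y$ be a direction and $Q=Q_Y$. By \eqref{eq:ct} and continuity in $\la$, the function $\psi_Q$ satisfies an equation as in lemma \ref{lem:ray}, with the $z_j$ of the form $\ip{w(\la+\nu)}{Y}$. Lemma \ref{lem:sign} gives $\Re z_j\leq\max_w\ip{w\Re\la}{Y}$. Lemma \ref{lem:ray}, (S1) and (S3) now give the bound on $C(\delta,T)$ for $\delta$ small. Finitely many such sectors cover $[G]$ outside a compact set.
\end{pf}

By \eqref{eq:sob} the derivatives of $\psi$ are controlled as well. So on the set $\|\Re\la\|<B$, the series is meromorphic with values in one space $\Tc_N([G])$, where $N$ does not depend on $\ph$. The same remark applies to $E^Q$.

\subsection{Poles}

\pg{Polar parts come from smaller parameters.} Fix a block $b$. Choose $\kappa>0$ that is at most every positive difference $a(\ph')-a(\ph)$, where $\ph$ and $\ph'$ run over the finite set $\bigcup_P\Bc_{P,b}$.

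\begin{st}{Lemma}\label{lem:descent}
Let $\ph\in\Bc_{P,b}$ with $P\neq G$, and let $\la$ be an interior point of $\Uc_P$. Let $q$ be a polynomial such that $qE(\ph,\cdot)$ is holomorphic at $\la$. Let $D$ have order less than the order of vanishing of $q$ at $\la$, and put $\psi=D(qE)(\ph,\la)$.
\begin{enumerate}
\item The form $\psi$ is a sum of Laurent coefficients at pairs $(\ph_i,\la_i)$ with $\ph_i\in\Bc_{P_i,b}$, $\la_i\in\Uc_{P_i}$ and $\|\Re\la_i\|^2\leq\|\Re\la\|^2-\kappa$.
\item If $\psi\neq0$, then $\Im\la$ is orthogonal to a root of $N_P$.
\end{enumerate}
\end{st}

\begin{pf}
Put $\mu=\Re\la$. In the cuspidal components of \eqref{eq:ct}, the terms $w=1$ are entire in $\la$, so they do not contribute to $\psi$. The cuspidal exponents of $\psi$ are therefore of the form $\eta=w(\la+\nu)$, with $w\notin W^P$ and $\nu$ a cuspidal exponent of $\ph$. Put $X=(\Re\eta)_+$. Lemma \ref{lem:sign} gives
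$$\|X\|^2=\ip{w\mu+w\nu}{X}\leq\ip{w\mu}{X}.$$
If $\|X\|\geq\|\mu\|$, this forces $X=w\mu$. That is impossible, because $w\mu$ is not dominant. So theorem \ref{thm:franke} writes $\psi$ as a sum of Laurent coefficients with $\|\Re\la_i\|<\|\mu\|$.

The cuspidal exponents $\eta'$ of the $i$-th term satisfy $\|\Re\eta'\|^2=\|\Re\la_i\|^2+a(\ph_i)$. Forms in different blocks, or with different values of this number, are linearly independent. We may thus keep only the terms of the block $b$ for which it equals $\|\mu\|^2+a(\ph)$. This proves assertion 1.

If $\psi\neq0$, it shares a cuspidal exponent with one of the terms. Hence $\la_i+\nu_i=w(\la+\nu)$ for some $i$, some $w\in W$ and some cuspidal exponent $\nu_i$ of $\ph_i$. Since $\nu$ and $\nu_i$ are real, $w\Im\la$ lies in $\ag_{P_i}$. Suppose that $\Im\la$ is orthogonal to no root of $N_P$. Then $w\ag_P\subset\ag_{P_i}$. Projecting the identity on $w\ag_P$ gives $\|\Re\la_i\|\geq\|\mu\|$, a contradiction.
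\end{pf}

\pg{The polynomial $p$.} The singularities of residual Eisenstein series are studied in \cite{Fr99,Mu}. We include a proof of the statement that we need.

\begin{st}{Proposition}\label{prop:poles}
Only finitely many singular hyperplanes of $E(\ph,\cdot)$ meet $\Uc_P$. Each of them has an equation $\ip{\la}{\alpha^\vee}=c$ with $\alpha$ positive and $c>0$.
\end{st}

\begin{pf}
We may assume that $\ph\in\Bc_P$. Consider such a hyperplane, with $\alpha$ positive. Then $\Re c\geq0$, and $\Re c\neq0$ because the hyperplane misses $i\ag_P$. So it meets the interior of $\Uc_P$. If $\Im c\neq0$, then at a generic point the leading Laurent coefficient is nonzero and $\Im\la$ is orthogonal to no root. This contradicts lemma \ref{lem:descent}. Hence $c$ is real. It is bounded, because the hyperplane misses the domain of absolute convergence. Local finiteness concludes the proof.
\end{pf}

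\subsection{Mean square bounds}

\pg{The topology of $\Sc([G])$.} By the remark after lemma \ref{lem:growth}, the unitary series $E^Q(\ph,\la)$ have moderate growth with an exponent independent of $\ph$. So we can choose $A_0$ such that, for $A\geq A_0$ and $\Re\la=A\varpi_Q$,
$$E(x,\ph,\la)=\sum_{\delta\in Q(F)\backslash G(F)}E^Q(\delta x,\ph,\la).$$
The series converges absolutely and has moderate growth, see \cite[II.1.5]{MW}. We take $A_0$ so large that the same is true of $\sum_\delta e^{2A\ip{\varpi_Q}{H_Q(\delta x)}}$.

\begin{st}{Lemma}\label{lem:top}
The semi-norms $f\mapsto\|\hat f\|_{Q,A,k}$ are finite on $\Sc([G])$ and define its topology.
\end{st}

\begin{pf}
Put $v=e^{A\ip{\varpi_Q}{H_Q}}f_Q$. By the Cauchy--Schwarz inequality and unfolding,
$$\|v\|^2_{L^2([G]_Q)}\leq\int_{[G]}|f(x)|^2\sum_\delta e^{2A\ip{\varpi_Q}{H_Q(\delta x)}}dx .$$
The right derivatives of $H_Q$ are bounded. It follows that $\|\Dc^kv\|_{L^2}$ is a continuous semi-norm in $f$. Unfolding also gives $\hat f_P(\ph,A\varpi_Q+\la)=\Fc^Qv(\ph,\la)$ for $\la\in i\ag_P$. By \eqref{eq:planch}, the semi-norms $\|\hat f\|_{Q,A,k}$ and $\|\Dc^kv\|_{L^2}$ are equivalent.

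Conversely, by \eqref{eq:sob} these semi-norms bound the supremum of
$$|\Rr(X)f_Q(x)|\,e^{A\ip{\varpi_Q}{H_Q(x)}}\|x\|_Q^{-N_0}.$$
For $Q=G$ they thus control $f$ in $\Tc_{N_0}([G])$. On a thin sector with $Q=Q_Y$ we have $\ip{\varpi_Q}{H_Q(x)}\gg u$. Taking $A$ large and using (S3), we bound $e^{Bu}\Rr(X)f$ on the sector for any $B$. We finish by covering $[G]$ with sectors.
\end{pf}

\pg{Interpolation.} We need a form of the three lines theorem.

\begin{st}{Lemma}\label{lem:lines}
Let $h$ be meromorphic of finite order on $\C$ and holomorphic on the strip $0\leq\Re s\leq A$. Put $I(\sigma)=\int_\R|h(\sigma+iy)|^2dy$. Then $I(\sigma)\leq I(0)+I(A)$ for $0\leq\sigma\leq A$.
\end{st}

\begin{pf}
We may assume that the right side is finite. Let $V$ be the Poisson integral, in the strip, of the boundary values of $|h|^2$. The function $\log|h|^2-\log(V+\eps)$ is subharmonic, and it is $\leq0$ on the boundary. By the minimum modulus theorem it is bounded above by a fixed power of $|s|$ on a sequence of circles whose radii tend to infinity. The Phragm\'en--Lindel\"of principle gives $|h|^2\leq V$. We integrate over $\Re s=\sigma$.
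\end{pf}

\begin{st}{Proposition}\label{prop:hardy}
Let $\ph\in\Bc_P$, let $q$ be a polynomial, and let $A\geq A_0$. Let $\mu\in\ag_P$ be a combination of the fundamental weights with coefficients in $[0,A]$. For all $f\in\Sc([G])$,
$$\int_{\mu+i\ag_P}|qp\hat f_P(\ph,\cdot)|^2\leq\sum_{Q\supset P}\int_{A\varpi_Q+i\ag_P}|qp\hat f_P(\ph,\cdot)|^2 .$$
\end{st}

\begin{pf}
Suppose first that $f$ is a pseudo-Eisenstein series, built from a cusp form and a function in some $C_c^\infty(\ag_{P'})$. We unfold and apply \eqref{eq:ct}. Then $\hat f_P(\ph,\la)$ is a finite sum of derivatives, at points $\la+\nu$, of matrix coefficients of cuspidal operators $M(w,\cdot)$ multiplied by entire functions of exponential type.

Each $M(w,\cdot)$ is a product of rank one operators. These are attached to the roots made negative by $w$, which are roots of $N_P$. By M\"uller's theorem, $\hat f_P(\ph,\cdot)$ is therefore an entire function of finite order divided by a product $\prod_jh_j(\ell_j(\la))$. Here each $h_j\neq0$ is entire of finite order, and each $\ell_j$ is a nonconstant affine form on $\ag_{P,\C}$.

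We write $\la$ in the basis of fundamental weights and apply lemma \ref{lem:lines} to each coordinate in turn. At each step, the function has finite order in that coordinate for almost all imaginary parts of the other ones. The vertices of the box are the points $A\varpi_Q$, so the inequality follows.

These pseudo-Eisenstein series span a dense subspace of $\Sc([G])$. Indeed, a continuous linear form that kills them becomes, after convolution with any $K$-finite test function, a function of uniform moderate growth with no cuspidal component. The right side of the inequality is continuous in $f$ by lemma \ref{lem:top}. Fatou's lemma gives the general case.
\end{pf}

\pg{The bound.} Let $m(\la)$ be a function defined on a union of planes $\mu+i\ag_P$. We call it \emph{tempered} if, for some $d$, the integrals $\int_{\mu+i\ag_P}|m(\la)|^2(1+\|\la\|)^{-d}d\la$ are bounded uniformly in $\mu$.

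\begin{st}{Theorem}\label{thm:bound}
Let $\ph\in\Bc_P$ and $B\geq0$. There is $N$ such that, for every continuous semi-norm $\sn$ on $\Tc_N([G])$, the function $\sn(pE(\ph,\la))$ is tempered on $\{\la\in\Uc_P\mid\|\Re\la\|\leq B\}$. The same holds on $i\ag_P$ for $E^Q(\ph,\la)$ and $\Tc_N([G]_Q)$.
\end{st}

\begin{pf}
By proposition \ref{prop:hardy} and lemma \ref{lem:top}, the $L^2$-norm of $p\hat f_P(\ph,\cdot)$ on each of these planes is bounded by one continuous semi-norm of $f$. This semi-norm involves finitely many derivatives. We can thus take for $f$ the function $y\mapsto K_g(x,y)$, where $K_g$ is the kernel of $\Rr(g)$ on $[G]$ and $g\in C_c^m(G(\A))$ with $m$ large. Its semi-norm is at most a power of $\|x\|$, and its transform is $\Rr(g)E(x,\ph,\la)$.

Since $E(\ph,\la)$ is an eigenfunction of $\Dc$, formula \eqref{eq:param} gives the inequality of theorem \ref{thm:introbound}. We multiply it by $\|x\|^{-N}$, integrate over $[G]$ and apply \eqref{eq:sob}. This proves the first assertion. The second is the case $B=0$ for the group $M_Q$, because $|p|\gg1$ on the imaginary axis.
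\end{pf}

\section{The Paley--Wiener theorem}\label{sec:pw}

\subsection{The case of one block}

\pg{Statement.} Fix a block $b=(\chi,\tau)$. We consider families $\Phi$ that vanish on all other blocks. For $\ph\in\Bc_P$ we put $(\Dc\Phi)_P(\ph,\la)=(\Lambda_\ph-\ip{\la}{\la})\Phi_P(\ph,\la)$.

\begin{st}{Theorem}\label{thm:block}
Let $\kappa>0$, and let $\Vc$ be a set of such families that is stable under $\Dc$. Assume that every $\Phi\in\Vc$ satisfies \emph{(PW1)} and the following two conditions.
\begin{itemize}
\item[(a)] The functional equations $\Phi(M(w,\la)\ph,w\la)=\Phi(\ph,\la)$ hold on the imaginary axes.
\item[(b)] Let $\ph\in\Bc_{P,b}$. Let $\Hy$ be a hyperplane along which $p$ vanishes to order $n$, let $\partial$ be the normal derivative, and let $j<n$. For $\la$ in a dense subset of $\Hy\cap\Uc_P$, there is a relation
$$\partial^j(pE)(\ph,\la)=\sum_iD_i(pE)(\ph_i,\la_i),\qquad\ph_i\in\Bc_{P_i,b},\quad\la_i\in\Uc_{P_i},\quad\|\Re\la_i\|^2\leq\|\Re\la\|^2-\kappa,$$
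that remains true when $E$ is replaced by $\Phi$.
\end{itemize}
Then every $\Phi\in\Vc$ is the transform of an element of $\Sc([G])$.
\end{st}

The proof ends in \S\ref{pg:end}. To $\Phi\in\Vc$ we attach the wave packet
$$f=f_\Phi=\sum_Pc_P^G\sum_{\ph\in\Bc_{P,b}}\int_{i\ag_P}\Phi_P(\ph,\la)E(\bar\ph,-\la)\,d\la .$$
By (PW1) and theorem \ref{thm:bound}, the integral converges absolutely in some $\Tc_N([G])$. By (a) and \S\ref{pg:planch}, $f$ is square-integrable and $\Fc^Gf=\Phi$. We also have $\Dc f_\Phi=f_{\Dc\Phi}$. We put
$$t=\sup\{r\mid |f_\Phi|_{-r}<\infty\text{ for all }\Phi\in\Vc\},$$
and we shall prove that $t=\infty$.

\pg{A shift of contour.} For a direction $Y$, for $P\subset Q=Q_Y$ and for $\sigma>0$, let
$$\Sigma(\sigma)=\{\la\in\ag_{P,\C}\mid\Re\la\in[0,\sigma]Y\}\subset\Uc_P .$$

\begin{st}{Lemma}\label{lem:shift}
Let $\ph'\in\Ac_P^2$. There are $d$ and $N$ with the following property. Let $\Theta$ be holomorphic near $\Sigma(\sigma)$. Assume that $(1+\|\la\|)^dp\Theta$ has bounded $L^2$-norms on the planes of $\Sigma(\sigma)$, and that $p$ has no zero on $\sigma Y+i\ag_P$. Then
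$$\int_{i\ag_P}\Theta(\la)E^Q(e^{uY}x',\ph',-\la)\,d\la\ll e^{(\ip{\rho}{Y}-\sigma)u}\|x'\|_Q^N .$$
\end{st}

\begin{pf}
Write $\la=iy+sY$ with $y$ real and orthogonal to $Y$. The Eisenstein series equals $e^{(\ip{\rho}{Y}-s)u}E^Q(x',\ph',-iy)$. We have $|p|\gg1$ on $\Re s=0$ and on $\Re s=\sigma$. For fixed $y$, the same holds when $|\Im s|$ is large. So for almost all $y$ the function $\Theta$ is integrable on the strip and on its two sides, and we can move the contour to $\Re s=\sigma$. We conclude with the Cauchy--Schwarz inequality and theorem \ref{thm:bound}.
\end{pf}

\subsection{A first exponential decay}

\pg{The main part of the constant term.} This step does not use condition (b).

\begin{st}{Proposition}\label{prop:start}
We have $t>0$.
\end{st}

\begin{pf}
Let $Y$ be a direction and $Q=Q_Y$. For imaginary $\la$, write \eqref{eq:ct} as $E_Q=E^0+E^-$, where $E^0$ collects the terms with $P_w=P$. The operators $M(w,\la)$ in $E^0$ are unitary on finite dimensional spaces. By theorem \ref{thm:bound}, the semi-norms of $E^0$ in some $\Tc_N([G]_Q)$ are tempered. Hence so are those of $E^-$.

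By lemma \ref{lem:sign}, there is $r>0$ such that the exponents of $E^-$ along $Y$ have real part at most $-r$. Lemma \ref{lem:ray} and \eqref{eq:conv} show that $|E^-|_{-r/2,\,C}$ is tempered, for a thin enough sector $C$. By (PW1), the contribution of $E^-$ to $f_Q$ has finite norm $|\cdot|_{-r/2,\,C}$.

By (a) and unitarity, the contribution of $E^0$ to $f_Q$ is a linear combination of integrals
$$\int_{i\ag_{P'}}\Phi_{P'}(\ph',\la)E^Q(\bar\ph',-\la)\,d\la,\qquad P'\subset Q,\quad\ph'\in\Bc_{P',b}.$$
For small $\sigma$, the polynomial $p$ has no zero on $\Sigma(\sigma)$. By lemma \ref{lem:shift} and \eqref{eq:conv}, these integrals have finite norm $|\cdot|_{-\sigma/2,\,C}$ after we shrink $C$.

With (S3), $f$ decays at a positive rate on $C$. Neither the rate nor $C$ depends on $\Phi$. We cover $[G]$ with sectors.
\end{pf}

\pg{The transform inside a ball.} Now $f$ can be paired with some non-unitary Eisenstein series.

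\begin{st}{Corollary}\label{cor:ball}
At every $\la\in\Uc_P$ with $\|\Re\la\|<t$, the functions $p\Phi_P(\ph,\cdot)$ and $\int f\,pE(\ph,\cdot)$ have the same germ. The integral may be differentiated under the integral sign.
\end{st}

\begin{pf}
By lemma \ref{lem:growth}, the integral converges locally uniformly on a neighborhood of this convex set. The two holomorphic functions agree on $i\ag_P$.
\end{pf}

\subsection{Improving the decay}

\pg{Truncation on a sector.} In this subsection we assume that $t<\infty$. We fix a direction $Y$ and put $Q=Q_Y$. For a sector $C$, for $P\subset Q$ and for $\ph\in\Bc_{P,b}$, we define a function on $[G]$ by
$$E^\flat(\ph,\la)=E(\ph,\la)-\mathbf 1_C\,E^Q(\ph,\la).$$
The series $E^Q$ is holomorphic near every $\Sigma(\sigma)$, because $E^Q(\ph,\la+sY)=e^{s\ip{Y}{H_Q}}E^Q(\ph,\la)$.

\begin{st}{Lemma}\label{lem:flat}
There are a sector $C=C(\delta,T)$ and numbers $t'<t<\sigma$ such that, for all $P$ and $\ph$ as above, the function $|pE^\flat(\ph,\la)|_{t'}$ is tempered on $\Sigma(\sigma)$ and locally bounded near $\Sigma(\sigma)$.
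\end{st}

\begin{pf}
We take $\sigma<t+1$. By theorem \ref{thm:bound}, the semi-norms of $pE$ and of $pE^Q$ are tempered on $\Sigma(\sigma)$, in spaces $\Tc_N$ where $N$ depends neither on $\sigma$ nor on $C$.

The term $w=1$ of \eqref{eq:ct} is $E^Q(\ph,\la)$. The other $w$ do not fix $Y$, so $\ip{wY}{Y}\leq\theta$ for some $\theta\in(0,1)$. By lemma \ref{lem:sign}, on $\Sigma(\sigma)$ the exponents of $E_Q-E^Q$ along $Y$ have real part at most $\theta\sigma$. Lemma \ref{lem:ray}, \eqref{eq:conv} and (S3) show that $|pE^\flat|_{\theta\sigma+c\delta,\,C}$ is tempered, with $c$ independent of $\delta$. We choose $\delta$ such that $\theta t+c\delta<t$.

Outside $C$ we have $E^\flat=E$. By (S2) there is $\theta'\in(0,1)$ such that, for all $w$ and all $x\in\sg$ outside $C$,
$$\ip{wY}{H(x)}\leq\theta'\|H(x)\|+O(1).$$
By lemma \ref{lem:growth}, the norm $|pE|_{\theta'\sigma+\eps}$ on the complement of $C$ is tempered. We choose $\eps$ such that $\theta't+\eps<t$.

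Finally we take $\sigma>t$ close to $t$, and $t'<t$ larger than both $\theta\sigma+c\delta$ and $\theta'\sigma+\eps$. The exponents depend continuously on $\la$, so the same estimates give local boundedness near $\Sigma(\sigma)$.
\end{pf}

We decrease $\sigma$, keeping $\sigma>t$, so that $\sigma^2-\kappa<t^2$ and no polynomial $p_{P,b}$ vanishes on $\sigma Y+i\ag_P$.

\pg{Cancellation of the poles.} Since $t'<t$, we can define near $\Sigma(\sigma)$ the meromorphic function
$$\Psi(\ph,\la)=\Phi_P(\ph,\la)-\int_{[G]}f\,E^\flat(\ph,\la).$$
The product $p\Psi$ is holomorphic. It is tempered on $\Sigma(\sigma)$, with an exponent $d$ that does not depend on $\Phi$.

\begin{st}{Lemma}\label{lem:cancel}
The function $\Psi(\ph,\cdot)$ is holomorphic near $\Sigma(\sigma)$. On $i\ag_P$ it equals $\Fc^Q(\mathbf 1_\Cc f_Q)(\ph,\cdot)$.
\end{st}

\begin{pf}
On $i\ag_P$, corollary \ref{cor:ball} gives $\Psi=\int_CfE^Q$. By (S1) this equals $\int_\Cc f_QE^Q$.

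Let $\Hy$, $n$ and $j$ be as in (b). Take a small ball centered at a point of $\Hy\cap\Sigma(\sigma)$, on which $\|\Re\la\|^2-\kappa<t^2$. Let $\la$ be a point of the ball at which (b) provides a relation. The function $pE^Q$ vanishes to order $n$ along $\Hy$, so $\partial^j(pE^\flat)=\partial^j(pE)$ at $\la$. Therefore
$$\partial^j(p\Psi)(\ph,\la)=\sum_i\Big(D_i(p\Phi_{P_i})(\ph_i,\la_i)-\int f\,D_i(pE)(\ph_i,\la_i)\Big).$$
Each term vanishes by corollary \ref{cor:ball}, because $\|\Re\la_i\|<t$.

The hyperplane $\Hy$ meets the interior of $\Uc_P$. So these points $\la$ are dense in a nonempty open part of the intersection of $\Hy$ with the ball. Hence $\partial^j(p\Psi)$ vanishes on all of that intersection. As this holds for every $\Hy$ and every $j<n$, the function $p\Psi$ is divisible by $p$ on the ball.
\end{pf}

\pg{The gain.} We now turn the holomorphy of $\Psi$ into decay.

\begin{st}{Proposition}\label{prop:gain}
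There are $t_Y>t$ and a sector $C'$ around $Y$ such that $|f_\Phi|_{-t_Y,\,C'}<\infty$ for all $\Phi\in\Vc$.
\end{st}

\begin{pf}
Let $g\in C_c^m(G(\A))$ be one of the functions of \eqref{eq:param}, with $m$ large. Since $\Pi_\chi f_Q=f_Q$, we have
\begin{equation}\label{eq:split}
\Rr(g)f_Q=\Rr(g)\Pi_\chi(\mathbf 1_\Cc f_Q)+\int_{y\notin\Cc}K_{g,\chi}(\cdot,y)f_Q(y)\,dy .
\end{equation}
We evaluate this at $x=e^{uY}x'$ in a thinner sector $\Cc'=\Cc(\delta',T')$.

The set $\Cc$ is stable under $K$, so $\mathbf 1_\Cc f_Q$ has the same $K_\infty$-type as $f$. By \eqref{eq:planch} and lemma \ref{lem:cancel}, the first term of \eqref{eq:split} is
$$\sum_{P\subset Q}c_P^Q\sum_{\ph\in\Bc_{P,b}}\int_{i\ag_P}\Psi(\ph,\la)\,E^Q(x,I_P(-\la,g)\bar\ph,-\la)\,d\la ,$$
where $I_P$ is the induced representation. The operator $I_P(-\la,g)$ preserves the finite dimensional block that contains $\bar\ph$. Its matrix coefficients are entire, and they are $O((1+\|\la\|)^{-m})$ when $\Re\la$ is bounded. For $m$ large, lemma \ref{lem:shift} bounds the first term by a multiple of $e^{(\ip{\rho}{Y}-\sigma)u}\|x'\|_Q^N$. By \eqref{eq:conv}, its norm $|\cdot|_{-t_Y,\,C'}$ is finite for $t_Y=(t+\sigma)/2$ and $\delta'$ small.

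Left translation by $a=e^{uY}$ commutes with $\Rr(g)\Pi_\chi$. So the second term is
$$\int_{ay\notin\Cc}K_{g,\chi}(x',y)f_Q(ay)\,dy .$$
For $u>2T$, the condition $ay\notin\Cc$ forces $\|y\|_Q\gg e^{c_1\delta u}$, with a fixed $c_1>0$. Moreover $f_Q(ay)\ll e^{N_2u}\|y\|_Q^{N_2}$ for a fixed $N_2$. By \eqref{eq:ker}, for every large $N$ the second term is
$$\ll\exp\big(\big((N+N_1)\delta'+N_2-(N-N_3)c_1\delta\big)u\big),$$
where $N_3$ is fixed. We take $\delta'<c_1\delta/2$, then $N$ large, then $m$ large. The second term then decays faster than the bound for the first.

None of these choices depends on $\Phi$. We apply the result to $(g_1,\Phi)$ and to $(g_2,\Dc^k\Phi)$. By \eqref{eq:param} we get $|f_Q|_{-t_Y,\,C'}<\infty$, and (S3) transfers the bound to $f$.
\end{pf}

\subsection{End of the proofs}

\pg{Proof of theorem \ref{thm:block}.}\label{pg:end} By proposition \ref{prop:start}, $t>0$. Suppose that $t$ is finite. Finitely many of the sectors of proposition \ref{prop:gain} cover $[G]$ outside a compact set. Then all the $f_\Phi$ decay at a common rate larger than $t$, which is absurd. Hence $t=\infty$, and all the functions $\Dc^kf$ are rapidly decreasing. By \eqref{eq:sob}, $f$ belongs to $\Sc([G])$. Its transform agrees with $\Phi$ on the imaginary axes, hence everywhere. \hfill$\square$

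\pg{Proof of theorem \ref{thm:main}.} Let $f\in\Sc([G])$. Then $\hat f$ satisfies (PW1) by proposition \ref{prop:hardy}, and (PW3) by lemma \ref{lem:top}. It satisfies (PW2) because integration against $f$ commutes with derivatives in $\la$. By lemma \ref{lem:top}, the map $f\mapsto\hat f$ is a topological embedding. Its image is closed, since $\Sc([G])$ is complete and $\PW$ is Hausdorff.

For $\Phi\in\PW$, let $\Phi_b$ be the family that equals $\Phi$ on the block $b$ and vanishes on the others. We apply theorem \ref{thm:block} to the set of all the $\Phi_b$. This set is stable under $\Dc$, because $\Dc$ maps a relation among Eisenstein series to another relation. The functional equations are instances of (PW2). By lemma \ref{lem:descent}, relations as in (b) exist at all interior points of $\Uc_P$ on $\Hy$, and $\Phi$ satisfies them by (PW2). So each $\Phi_b$ lies in the image.

By (PW3), the series $\sum_b\Phi_b$ converges to $\Phi$ in $\PW$. Hence $\Phi$ lies in the image. \hfill$\square$

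\section{The Borel Eisenstein series of $\GL_n(\Z)$}\label{sec:gl}

\subsection{Necessity of the conditions}

\pg{The wheel condition.} We use the notation of \S\ref{pg:zeta}. The rank one intertwining factor is $\gamma(-s)/\gamma(s)$. So the only cuspidal component of $E^\sharp$ is its constant term along the Borel subgroup,
\begin{equation}\label{eq:shuffle}
\sum_{w\in\mathfrak S_n}e^{\ip{w\la+\rho}{H}}\prod_{i<j}\gamma\big((w\la)_i-(w\la)_j\big).
\end{equation}
This is symmetric. It is entire, being an alternating entire function divided by the Vandermonde product. A meromorphic family of automorphic forms is holomorphic as soon as its cuspidal components are, \cite[I.4.10]{MW}. Hence $E^\sharp$ is entire and symmetric.

Now set $\la_1=\la_2+1$, and consider the order in which a term of \eqref{eq:shuffle} places $\la_1,\la_2,\la_3$.
\begin{itemize}
\item If $\la_1$ precedes $\la_2$, the term contains $\gamma(1)=0$.
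\item If $\la_2$ precedes $\la_3$, it contains $\xi(1+\la_2-\la_3)=\xi(\la_3-\la_2)$.
\item Otherwise $\la_3$ precedes $\la_1$, and it contains $\xi(1+\la_3-\la_1)=\xi(\la_3-\la_2)$.
\end{itemize}
The zeros of $\xi$ lie in $0<\Re s<1$, so no denominator vanishes identically on a component of the divisor of $\xi(\la_3-\la_2)$. Thus \eqref{eq:shuffle} satisfies (W2). By the same principle, so does $E^\sharp$.

\pg{The decay.} Let $f\in\Sc(X_n)$ and $U=\int fE^\sharp$. Then $U$ is entire and symmetric, and it satisfies (W2). We may take $p=\prod_{i<j}(\la_i-\la_j-1)$, and then
$$U(\la)\prod_{i<j}(\la_i-\la_j)=p(\la)\hat f(\la)\prod_{i<j}\xi(1+\la_i-\la_j).$$
In vertical strips, $\xi(s)$ is bounded by a polynomial times $e^{-\pi|\Im s|/4}$. By proposition \ref{prop:hardy}, the left side satisfies the $L^2$ form of (W1) for dominant $\Re\la$. By symmetry it does so for all $\Re\la$. The mean value inequality makes the bound pointwise. Division by a fixed polynomial preserves such bounds for entire functions. Hence $U\in\Wc_n$.

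\subsection{Specialization to segments}

\pg{The discrete data.} Let $b$ be the block formed by the trivial character of the diagonal torus and the trivial $K_\infty$-type, with $J=K_f$. By the classification of M\oe glin and Waldspurger \cite{MW89}, $\Ac^2_{P,b}$ is the line spanned by $e^{\ip{\rho_P}{H_P}}$. Let $E_P(\la)$ be the Eisenstein series of this function.

Let $P$ have type $(d_1,\dots,d_r)$, and let $z_1,\dots,z_r$ be the coordinates of $\la\in\ag_{P,\C}$. Let $\rho^P$ be the half sum of the positive roots of $M_P$. The coordinates of $\la-\rho^P$ form the increasing segments
$$I_a=\{z_a-\tfrac{d_a-1}2,\ \dots,\ z_a+\tfrac{d_a-1}2\},\qquad1\leq a\leq r .$$
The Borel Eisenstein series of $M_P$ equals $1$ at $-\rho^P$. Indeed, every term $w\neq1$ of its constant term contains the factor $\gamma(1)/\gamma(-1)=0$, and the other factors are finite. Induction in stages gives
\begin{equation}\label{eq:spec}
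E^\sharp(\la-\rho^P)=\gamma_P(\la)E_P(\la),\qquad\gamma_P(\la)=c_P\prod_{a<a'}\ \prod_{x\in I_a,\ y\in I_{a'}}\gamma(x-y),
\end{equation}
with a constant $c_P\neq0$.

The rational parts of the factors telescope. Let $c$ run over the numbers $\frac{|d_a-d_{a'}|}2+1,\dots,\frac{d_a+d_{a'}}2$, in steps of $1$, and put
$$p_P=\prod_{a<a'}\prod_c(z_a-z_{a'}-c),\qquad q_P=\prod_{a<a'}\prod_c(z_a-z_{a'}+c-1).$$
Then $\gamma_P=c_P\,p_P\,\Xi_P^-\,\Xi_P^+/q_P$. Here $\Xi^-_P\Xi_P^+$ is the product of the factors $\xi(1+x-y)$. We write $x-y=z_a-z_{a'}+k$, and we put a factor in $\Xi_P^-$ if $k<0$ and in $\Xi_P^+$ if $k\geq0$. On $\Uc_P$, the function $\Xi_P^+$ has no zero, and $q_P$ vanishes only where two segments coincide.

\pg{Divisibility.} The next argument is the specialization method of the theory of shuffle algebras, see \cite{FO,Ne}.

\begin{st}{Lemma}\label{lem:div}
Let $U$ be symmetric and entire, and assume \emph{(W2)}. Then $U(\la-\rho^P)/\Xi^-_P(\la)$ is entire on $\ag_{P,\C}$.
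\end{st}

\begin{pf}
We regard $U$ as a function on $\C^n$ that is invariant under diagonal translations. Factors attached to different pairs $a<a'$ have no common divisor, so we may fix a pair.

Suppose that $d_a\geq d_{a'}$. We specialize $d_a$ of the variables to the segment $I_a$ and leave the others free. Let $y$ be a free variable, and let $x\in I_a$ be such that $x+1\in I_a$. By (W2) and symmetry, the restriction of $U$ is divisible by $\xi(y-x)=\xi(1+x-y)$. These factors are pairwise coprime, because the zeros of $\xi$ lie in an open strip of width $1$. So their product divides the restriction.

We now specialize the remaining variables. We obtain all the factors of the pair except those where $x$ is the last element of $I_a$. For the missing ones $k\geq(d_a-d_{a'})/2\geq0$, so they do not occur in $\Xi_P^-$.

If $d_a<d_{a'}$, we specialize $I_{a'}$ first and use its pairs $(y,y-1)$. The missing factors are those where $y$ is the first element of $I_{a'}$, and for them $k>0$.
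\end{pf}

We apply the lemma to $E^\sharp(x,\cdot)$. With \eqref{eq:spec}, it shows that $p_PE_P$ is holomorphic near $\Uc_P$. So we may take $p=p_P$.

\subsection{Proof of theorem \ref{thm:zeta}}

\pg{The family attached to $U$.} Let $U\in\Wc_n$. We define a family on the block $b$ by
$$\Phi_P(\la)=\frac{U(\la-\rho^P)}{\gamma_P(\la)},\qquad\text{so that}\qquad p_P\Phi_P=\frac{q_P}{c_P\,\Xi_P^+}\cdot\frac{U(\la-\rho^P)}{\Xi_P^-}.$$
These families form a set that is stable under $\Dc$, since $\Wc_n$ is stable under multiplication by $\ip{\la}{\la}$. It remains to check the hypotheses of theorem \ref{thm:block}. The theorem then gives $f\in\Sc(X_n)$ with $\hat f=\Phi$, and the case $P=P_0$ reads $\int fE^\sharp=U$.

\pg{Condition (PW1).} Holomorphy follows from lemma \ref{lem:div}. For the decay we use the lower bound
\begin{equation}\label{eq:low}
|\xi(s)|\gg(1+|s|)^{-C}e^{-\pi|\Im s|/4},
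\end{equation}
where $\Re s$ is bounded. It is classical for $\Re s\geq1$ and for $\Re s\leq0$. By \cite[theorem 9.7]{Ti}, it also holds for $-1\leq\Re s\leq2$ on a set of horizontal lines with bounded gaps.

So every point of the critical strip lies in a rectangle of bounded size on whose boundary \eqref{eq:low} holds. By the maximum principle, dividing an entire function by one factor of $\Xi_P^-$ costs a polynomial times $e^{\pi|\Im(z_a-z_{a'})|/4}$, provided that the quotient is entire. On $\Uc_P$ the factors of $\Xi_P^+$ have the same cost, directly by \eqref{eq:low}. The product of all these exponentials is compensated exactly by the exponential in (W1). Hence $p_P\Phi_P$ decreases rapidly on the parts of $\Uc_P$ where $\Re\la$ is bounded.

\pg{Conditions (a) and (b).} Let $w$ permute the segments, and let $P'$ be the resulting parabolic subgroup. By \eqref{eq:spec} and the symmetry of $E^\sharp$, the operator $M(w,\la)$ is multiplication by $\gamma_{P'}(w\la)/\gamma_P(\la)$. Since $U$ is symmetric, (a) follows.

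The zeros of $p_P$ are simple. Let $\la\in\Uc_P$ be a generic point of the hyperplane $z_a-z_{a'}=c$. Then $I_a\cup I_{a'}$ is a segment of length $\frac{d_a+d_{a'}}2+c$, and $I_a\cap I_{a'}$ is a segment of length $\frac{d_a+d_{a'}}2-c$, possibly empty. We replace $I_a$ and $I_{a'}$ by these two, and we order all the segments by decreasing real part of their centers. This gives $P'$ and $\la'\in\Uc_{P'}$ such that $\la'-\rho^{P'}$ is a permutation of $\la-\rho^P$.

The function $\gamma_P/p_P$ is finite and nonzero at $\la$, because $\la$ is generic and $\xi$ has no zero at an integer. The function $\gamma_{P'}/p_{P'}$ is finite at $\la'$, because no two of the new segments coincide. The symmetry of $E^\sharp$ gives
$$(p_PE_P)(\la)=\frac{(\gamma_{P'}/p_{P'})(\la')}{(\gamma_P/p_P)(\la)}\;(p_{P'}E_{P'})(\la'),$$
and the symmetry of $U$ gives the same relation for $\Phi$. Finally,
$$\|\Re\la\|^2-\|\Re\la'\|^2=\|\rho^{P'}\|^2-\|\rho^P\|^2 .$$
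The number $\|\rho^P\|^2$ is a fixed positive multiple of $\sum_a(d_a^3-d_a)$, so the right side is positive by convexity. It takes finitely many values. This proves (b), and with it theorem \ref{thm:zeta}. \hfill$\square$

\end{document}
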